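\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\folds}{\rightsquigarrow}

\begin{document}

\title[Two-generator 3-manifolds]{Two-generator 3-manifolds and
planar Heegaard surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Scharlemann's conjecture that every non-trivial knot with a
two-generator group has tunnel number one. More generally, we show that among
irreducible orientable 3-manifolds with empty or toroidal boundary, only
certain graph manifolds can have rank two and Heegaard genus greater than two.

Both results come from a theorem, valid in every rank, about 3-orbifold groups
generated by half-turns. It also shows that the bridge number of any link is the
least number of meridians which generate its $\pi$-orbifold group.
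\end{abstract}

\maketitle

\section{Introduction}

A Heegaard splitting of genus $g$ of a closed orientable 3-manifold, or of a knot
exterior, provides $g$ generators for the fundamental group. So the rank of the
group is at most the Heegaard genus of the manifold, and Waldhausen asked whether
the two numbers always agree. They do not. Boileau and Zieschang \cite{BZ} found
Seifert fibered spaces of rank two and genus three, and Li \cite{Li} found
hyperbolic manifolds for which the difference is arbitrarily large. In this paper
we study manifolds of rank two.

The exterior of a non-trivial knot has genus two exactly when the knot has tunnel
number one. Scharlemann conjectured that this happens whenever the knot group has
two generators (see \cite{Sch} and \cite[Problem 1.73]{Kirby}). Bleiler and Jones
\cite{BJ} verified the conjecture for satellite knots when one of the generators is
a meridian. We prove it for all knots.

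\begin{theorem}\label{knots}
If the group of a non-trivial knot in $S^3$ is generated by two elements, then the
knot has tunnel number one. In particular, its group is a one-relator group.
\end{theorem}

Weidmann \cite{W} found graph manifolds of rank two and genus three which are not
Seifert fibered. We will call a closed manifold a {\em Weidmann manifold} if it is
the union of two Seifert fibered spaces whose fibers meet once on their common
boundary torus, where one base is a M\"obius band with at most one cone point and
the other is a disk with two cone points, of orders $2$ and $2l+1$. Boileau and
Weidmann \cite{BW} analyzed the toroidal manifolds of rank two, leaving open the
genus of certain manifolds with a hyperbolic piece. We show that a hyperbolic piece
never leads to an exception.

\begin{theorem}\label{ranktwo}
Let $M$ be a compact, orientable, irreducible $3$-manifold with empty or toroidal
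boundary, which is neither Seifert fibered nor a Sol manifold. If $\pi_1(M)$ is
generated by two elements, then either $M$ has Heegaard genus two or $M$ is a
Weidmann manifold.
\end{theorem}

For closed hyperbolic manifolds with a given lower bound on the injectivity radius,
this conclusion was obtained, up to finitely many exceptions, in unpublished work of
Agol (see Souto \cite{Souto}).

The special feature of rank two is J\o rgensen's observation \cite{J} that two
isometries of ${\bf H}^3$ with no common fixed point at infinity are inverted by a
single rotation of order two. Once such a symmetry is present, the number of
generators is irrelevant. Let $\tau$ be a smooth orientation-preserving involution
of $M$, and let $\pi_1(M/\tau)$ be the orbifold fundamental group of the quotient,
i.e.\ the group of all lifts of $\tau$ and of the identity to the universal cover of
$M$. We call an element of this group a {\em half-turn} if it has order two and
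has a fixed point.

\begin{theorem}\label{halfturns}
Let $\tau$ be a smooth orientation-preserving involution of a compact, connected,
orientable $3$-manifold $M$. If $\pi_1(M/\tau)$ is generated by $n$ half-turns, then
$M$ has a $\tau$-invariant Heegaard surface of genus $n-1$ on which $\tau$ acts as a
hyperelliptic involution.
\end{theorem}

The {\em $\pi$-orbifold group} of a link in $S^3$ is the quotient of the link group
by the squares of all meridians. In this setting our argument computes the bridge
number.

\begin{theorem}\label{bridge}
The bridge number of a link in $S^3$ is the least number of meridians whose images
generate its $\pi$-orbifold group.
\end{theorem}

The case of two generators is treated by Boileau and Zimmermann \cite{BZim}. For
three generators, when the double branched cover is a graph manifold, see
Boileau-Weidmann \cite{BW2} and Boileau-Jang-Weidmann \cite{BJW}. Since meridians
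which generate the link group also generate the $\pi$-orbifold group, Theorem
\ref{bridge} is a strengthening of the meridional rank conjecture of Cappell and
Shaneson \cite[Problem 1.11]{Kirby}.

All of these results rest on a theorem about handlebodies. We say that oriented
closed curves $\gamma_1,\ldots,\gamma_m$ in the boundary of a handlebody $V$ form a
{\em spanning system} if there are elements $x_i\in\pi_1(V)$, with $x_i$ in the
conjugacy class of $\gamma_i$, which generate $\pi_1(V)$ and satisfy
$x_1\cdots x_m=1$. Equivalently, the curves bound a singular connected planar
surface which carries all of $\pi_1(V)$.

\begin{theorem}\label{planar}
Let $\gamma$ be a non-empty spanning system of disjoint simple closed curves in the
boundary of an orientable handlebody $V$. Then $\gamma$ bounds a planar Heegaard
surface in $V$.
\end{theorem}

Heegaard surfaces with boundary are defined in section \ref{prelim}. The reader
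should be aware of the strength of Theorem \ref{planar}. Applied to parallel copies
of the curves in a Heegaard diagram of a homotopy sphere, it produces a splitting of
genus zero, so it contains the Poincar\'e conjecture, which is a theorem of Perelman
\cite{Per}. Our proof of Theorem \ref{planar} is combinatorial and does not use
Perelman's work. We therefore give each step in full, and point out in section
\ref{uncross} why the argument does not extend to surfaces of positive genus.

The method combines Stallings' folding of graphs \cite{St} with the classical
operation of cutting and pasting a singular surface along its double curves (see
Papakyriakopoulos \cite{Papa}). The folding of a singular 2-complex in a 3-manifold
was studied by Po\'enaru \cite{Po}, and the idea of moving a branch point along a
double curve appears in Osserman's work on the Plateau problem \cite{Oss}.

\bigskip\noindent
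{\bf Outline of paper:} Section \ref{prelim} contains two elementary lemmas and the
results we need on toroidal manifolds.

In section \ref{complex}, we replace the singular planar surface of Theorem
\ref{planar} by a 2-complex $K$ with at most four triangles at each edge. The
surface is one way of gluing these triangles together, and the fact that it carries
$\pi_1(V)$ means that it can be folded onto $K$. In section \ref{exchange}, we show
that one may remove a crossing which issues from a branch point, while keeping a
planar surface that folds onto $K$.

Section \ref{uncross} is the heart of the paper. We choose a planar surface with the
fewest crossings and fold it, one edge at a time. Each intermediate complex has a
positive and a negative side, and we show that both sides are again planar surfaces
which fold onto $K$. If a fold ever brought two crossing sheets together, then one
of the two sides would have a crossing at a branch point, contradicting minimality.
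In section \ref{thicken}, we see that a fold which meets no crossing changes a
thickening of the complex by a 2-handle or a boundary connected sum, or not at all.
This proves Theorem \ref{planar}.

In section \ref{orbifolds}, we prove Theorems \ref{halfturns} and \ref{bridge}. Here
the spanning system contains squares of meridians, each of which has a double point.
Section \ref{uncross} then provides an arc which cuts the surface into two pieces,
each bounded by one half of a square. We reverse one piece and glue it to the other,
and the square disappears. In section \ref{applications}, we construct the
involutions needed for Theorems \ref{knots} and \ref{ranktwo}.

\section{Preliminaries}\label{prelim}

All 3-manifolds are orientable and $I=[-1,1]$. A connected compact surface is
{\em planar} if it embeds in $S^2$. If it has $b\ge0$ boundary circles, then
$\chi+b\le 2$, with equality exactly when it is planar.

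\subsection{Heegaard surfaces}

Let $N$ be a compact connected 3-manifold and let $\gamma\subset\partial N$ be a
closed 1-manifold, possibly empty. A {\em Heegaard surface} for $(N,\gamma)$ is a
connected, two-sided, properly embedded surface $F$ with $\partial F=\gamma$, such
that $N$ is obtained from a product neighborhood $F\times I$ by attaching 2-handles
and 3-handles away from $\partial F\times I$. As usual, the handles may be
rearranged so that the 2-handles are attached first, along disjoint annuli in
$F\times\partial I$. In particular, if $F$ is planar, then so is every component of
$\partial N-\gamma$. When $\gamma$ is empty, $F$ is a Heegaard surface for $N$ in
the ordinary sense.

\begin{lemma}\label{operations}
The class of pairs $(N,\gamma)$ which have a planar Heegaard surface is closed under
the following operations:
\begin{enumerate}
\item attaching a ball along a disk, an annulus or a sphere in $\partial N-\gamma$,
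\item attaching a 2-handle along a component of $\gamma$, and deleting that
component from $\gamma$, and
\item joining two pairs by a 1-handle whose feet miss the curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Operation (1) either leaves the pair unchanged or adds a 2-handle or a 3-handle.
In (2), we cap off $F$ by the core of the handle. In (3), let $F_1$ and $F_2$ be the
Heegaard surfaces. We may slide the feet of the 1-handle into $F_1\times\partial I$
and $F_2\times\partial I$. The union of $F_1\times I$, $F_2\times I$ and the 1-handle
is then obtained from $(F_1\# F_2)\times I$ by attaching one 2-handle along the
circle of the connected sum. Hence $F_1\# F_2$ is a Heegaard surface.
\end{proof}

\subsection{Graphs in the sphere}

A {\em region} of a connected finite graph in $S^2$ is a component of its
complement. It is an open disk, and its frontier and its complement are connected.

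\begin{lemma}\label{regions}
Let $\Lambda$ and $\Lambda'$ be connected finite graphs in $S^2$. Let $\alpha$ be an
arc from a point of $\Lambda-\Lambda'$ to a point of $\Lambda'-\Lambda$ whose
interior lies in a region $U$ of $\Lambda$ and in a region $U'$ of $\Lambda'$. If
$\Lambda$ meets $\Lambda'$, then $\partial U$ meets $\partial U'$.
\end{lemma}

\begin{proof}
Suppose that the frontiers are disjoint. The connected set $\partial U'$ contains
the terminal point of $\alpha$, which lies in $U$, so $\partial U'\subset U$. Thus
the connected set $S^2-U$ misses $\partial U'$. It contains the initial point of
$\alpha$, which lies in $U'$. Therefore $\Lambda\subset S^2-U\subset U'$, and
$\Lambda$ misses $\Lambda'$.
\end{proof}

\subsection{Toroidal manifolds of rank two}

The following results are used only in section \ref{applications}.

\begin{theorem}\label{BWthm}{\rm (Boileau-Weidmann \cite[Theorem 1]{BW})}
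Let $M$ be as in Theorem \ref{ranktwo}, with $\pi_1(M)$ of rank two, and suppose that
its JSJ decomposition is non-trivial. Then one of the following holds:
\begin{enumerate}
\item $M$ has Heegaard genus two.
\item $M=S\cup H$, where $S$ and $H$ meet in a torus, $S$ is Seifert fibered over a
disk with two cone points or an annulus with one cone point, $H$ is hyperbolic, and
$\pi_1(H)$ is generated by two elements, one of which is the parabolic element
represented by the fiber of $S$.
\item $M$ is a Weidmann manifold.
\item $M$ is the union of the orientable circle bundle over the M\"obius band and a
hyperbolic manifold which is irregularly covered by the exterior of a hyperbolic
2-bridge link.
\end{enumerate}
\end{theorem}

Millichap and Worden \cite{MW} proved that the complement of a hyperbolic 2-bridge
link does not irregularly cover any hyperbolic 3-manifold, so case (4) does not
occur.

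\section{A 2-complex and its unfoldings}\label{complex}

In sections \ref{complex} through \ref{thicken}, we fix a handlebody $V$ and a
non-empty spanning system $\gamma=\gamma_1\cup\cdots\cup\gamma_m$. We allow the
curves to be immersed, with finitely many transverse double points. In this section
we turn these data into a combinatorial problem.

\subsection{The complex $K$}

Write $V=B_1\cup B_2$, where $B_1$ and $B_2$ are balls and $D=B_1\cap B_2$ is a union
of disjoint properly embedded disks. After an isotopy of $D$, the boundary of each
disk meets each $\gamma_i$, transversely and away from the double points.

Let $P$ be a connected planar surface and let $f:P\to V$ be a proper
$\pi_1$-surjective map, transverse to $D$, whose restriction to $\partial P$
parametrizes $\gamma$. We call the components of $f^{-1}(D)$ {\em traces}. They cut
$P$ into connected planar surfaces, which we call {\em pieces}. By a homotopy which
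changes neither $f|_{\partial P}$ nor the traces, we arrange that the traces are
immersed in $D$ in general position, and that {\em the images of any two traces in
the same disk cross}. The last condition is achieved by pushing fingers within the
disks.

The boundaries of the pieces which map to $B_i$ form a graph
$\Lambda_i\subset\partial B_i$ with vertices of valence two and four. Subdivide
$\Lambda_1$ and $\Lambda_2$, in the same way on $D$, so that they are simplicial.
Regard $B_i$ as the cone on $\partial B_i$ from a point $v_i$, and let $K$ be the
union of the cones on $\Lambda_1$ and $\Lambda_2$. We add an exterior collar to $V$,
so that each vertex $v$ of $K$ is surrounded by a small sphere $S_v$ containing its
link.

The edges of $K$ in $\gamma$ lie in one triangle. Every other edge lies in two or in
four triangles, and in the latter case we call it a {\em double edge}. The four
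triangles at a double edge are cyclically ordered. Each double edge joins some $v_i$
to a crossing point of $\Lambda_i$. It is {\em pinned} if that point is a double
point of $\gamma$. The vertices in $\gamma$ are {\em boundary vertices} and the
others are {\em interior}. Notice that both ends of a double edge which is not
pinned are interior.

\subsection{Unfoldings}

An {\em unfolding} is a cell complex $L$ made from one copy of each triangle of $K$
by performing some of the identifications of sides and of vertices which hold in
$K$. Of course, identified sides have identified endpoints. We require that the
sides over an edge which lies in two triangles be identified, and that the four
sides over a double edge $e$ be either all identified or identified in two pairs. In
the first case $e$ is {\em glued} in $L$. In the second case we call the two edges
of $L$ over $e$ its {\em strands}. There are three possible pairings. We say that
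$e$ is {\em crossed} if the paired triangles are opposite in the cyclic order, and
{\em split} otherwise. A vertex of $L$ is {\em crossed} if both strands of some
crossed edge end there.

If the strands of $e$ have a common endpoint, we may {\em fold} $e$ by identifying
the two strands, together with their other endpoints. We denote the result by $L/e$,
and we set $L/e=L$ if $e$ is already glued. We write $L\folds L'$ if $L'$ is obtained
from $L$ by a finite, possibly empty, sequence of folds. A fold induces a bijection
on components and a surjection on their fundamental groups, since this is so for the
1-skeleta \cite{St}. Further identifications never obstruct a fold, so we have:

\begin{lemma}\label{monotone}
Suppose that $L\folds L'$. If $e$ can be folded in $L$, then $L/e\folds L'/e$. The
relation $L\folds L'$ also persists if we identify two vertices of $L$ which lie
over the same vertex of $K$, and identify their images in $L'$.
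\end{lemma}

The link of a vertex $p$ of $L$ is a graph, with an edge for each corner of a
triangle at $p$ and a vertex for each edge of $L$ at $p$. We call its components the
{\em sheets} at $p$. The sheets at all the vertices over $v$ map to $S_v$. At each
split edge we push the two strands slightly apart, and join them by a short
{\em gap arc} in $S_v$ whose interior misses every sheet. After this, the sheets are
disjointly embedded, except for one transverse double point at each crossed edge. In
particular, the link of a vertex which is not crossed is embedded.

Let $L^\circ$ be the unfolding obtained from $L$ by giving each sheet its own vertex.
The components of $L^\circ$ are the {\em parts} of $L$. The {\em incidence graph} of
$L$ has a node for each part, a node for each vertex, and an edge for each sheet,
joining its part to its vertex. We say that $L$ is {\em tree-like} if this graph is
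a tree.

\subsection{Planar unfoldings}

Suppose that $L$ has no glued edges, that every pinned edge is crossed, and that
each vertex over a boundary vertex has only one sheet. Then the parts of $L$ are
surfaces, and their boundary circles parametrize the curves $\gamma_i$. The sheets
at an interior vertex $p$ are circles. We form a surface $S(L)$ by deleting a small
cone neighborhood of each such $p$, and attaching in its place a connected planar
surface bounded by these circles. If $k(p)$ is the number of sheets at $p$, then
\begin{equation}\label{euler}
\chi(S(L))=\#\{\text{triangles}\}-\#\{\text{edges}\}+\sum_p\bigl(2-k(p)\bigr).
\end{equation}
The components of $S(L)$ correspond to those of $L$, and (\ref{euler}) holds for each
of them. We say that $L$ is {\em planar} if it satisfies the conditions above and
every component of $S(L)$ is planar. Since planarity is detected by $\chi+b$, this
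does not depend on the attaching maps, not even on their orientations.

Identifying interior vertices in two different components of a planar unfolding
gives a planar unfolding, since it has the effect of a connected sum.

\begin{lemma}\label{cactus}
A connected planar unfolding is tree-like, and its parts are planar surfaces.
\end{lemma}

\begin{proof}
Suppose that there are $a$ parts, $u$ vertices and $s$ sheets. By (\ref{euler}), the
value of $\chi+b$ for $S(L)$, which is $2$, is the sum of its values for the parts,
minus $2(s-u)$. That sum is at most $2a$, with equality only if the parts are
planar. Since the incidence graph is connected, $s-u\ge a-1$, with equality only if
it is a tree. So equality holds in both places.
\end{proof}

We call $L$ {\em admissible} if it is planar and $L\folds K$. Since $K$ is connected,
an admissible unfolding is connected.

\begin{lemma}\label{exists}
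There exists an admissible unfolding.
\end{lemma}

\begin{proof}
Let $L$ be obtained from $P$ by replacing each piece by the cone on its boundary.
This is an unfolding in which every double edge is crossed, and we may take
$S(L)=P$. So $L$ is planar. Fold until no further fold is possible, obtaining $L^*$.
We must show that $L^*=K$.

Call two pieces equivalent if their cone points are identified in $L^*$. Consider
two traces over the same disk whose adjacent pieces in $B_1$ are equivalent. Their
images cross at some point $z$. The strands over $[v_1,z]$ acquire a common endpoint
over $v_1$, so this edge is glued in $L^*$. Hence the two points over $z$ are
identified, so $[z,v_2]$ is glued as well, and the adjacent pieces in $B_2$ are
equivalent. The same holds with $B_1$ and $B_2$ exchanged.

Let $Q$ be the graph dual to the traces in $P$, and let $\Theta$ be the graph dual to
the disks in $V$. Then $f$ induces a $\pi_1$-surjective map $Q\to\Theta$. Form
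$\bar Q$ from $Q$ by identifying equivalent vertices, and identifying edges over the
same edge of $\Theta$ whose ends are equivalent. By the previous paragraph,
$\bar Q\to\Theta$ is locally injective. A locally injective, $\pi_1$-surjective map
of connected graphs is injective \cite{St}, so $L^*$ has just one vertex over each
$v_i$. It follows that every double edge is glued. Any other vertex of $K$ with two
preimages in $L$ is an end of a double edge, so $L^*=K$.
\end{proof}

\section{Exchanging strands}\label{exchange}

In this section we describe the only move that we use to alter a planar unfolding.
It slits open two strands which leave a common vertex and rejoins the four sides in
a different way, so that they now have a common vertex at the other end.

If a circle is cut at two points, there are two new ways of rejoining the four ends.
Exactly one of them produces two circles.

\begin{lemma}\label{move}
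Let $L$ be a planar unfolding and let $e=[v,w]$ be a double edge, not pinned, whose
strands $x$ and $y$ have a common endpoint $p$ over $v$. Choose one of the other two
pairings of the sides over $e$. If $x$ and $y$ lie on the same sheet at $p$, we
require the choice which divides that circle in two. Then there is a planar
unfolding $L'$ such that
\begin{enumerate}
\item $L'$ has the chosen pairing over $e$ and the same pairings as $L$ elsewhere,
\item all the corners at the endpoints of $x$ and $y$ over $w$ belong to one vertex
of $L'$, and
\item $L'/e=L/e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We change the pairing over $e$, and must say how the corners over $v$ and $w$ are
grouped into vertices.

If $x$ and $y$ lie on different sheets at $p$, these sheets merge, and we keep $p$ as
a single vertex. If they lie on the same sheet, it divides into two circles, one
through each new strand. We give one of these circles its own vertex, and leave the
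other at $p$ with the remaining sheets. In both cases the sum in (\ref{euler})
increases by one.

If $x$ and $y$ have different endpoints over $w$, we identify them. Two vertices and
two sheets merge, so the sum decreases by one. If they have the same endpoint, we
keep it as a single vertex. Its number of sheets increases by at most one, so the sum
decreases by at most one. All other vertices are left unchanged.

This defines an unfolding $L'$ satisfying (1) and (2). The new strands meet over $w$,
and folding them reunites $p$ if it was divided, so (3) holds. Therefore the
components of $L$ and $L'$ consist of the same triangles. Only one component has
changed. It has the same boundary as before, and its Euler characteristic
(\ref{euler}) has not decreased. Since $\chi+b$ already had its greatest possible
value, this component is still planar.
\end{proof}

\section{Folding without crossings}\label{uncross}

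We now show that, unless a pinned edge intervenes, there is an admissible unfolding
which can be folded onto $K$ without ever meeting a crossing.

\begin{prop}\label{main}
Suppose that there is no admissible unfolding in which the two strands of a pinned
edge have a common endpoint. Then there is a sequence of unfoldings
$L_0,L_1,\ldots,L_r=K$, each obtained from its predecessor by folding one split
edge, such that $L_0$ is admissible and every $L_t$ is tree-like and has no crossed
vertex.
\end{prop}

We first make precise the two sides of an unfolding $L$. The triangles of $L$ at an
edge not in $\gamma$ divide the normal circle of that edge into two or four
{\em wedges}. A {\em coloring} of $L$ is a choice of normal direction for each
triangle such that, for every wedge, the normals of its two walls either both point
into it or both point out of it. The wedge is accordingly {\em positive} or
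{\em negative}. Reversing a coloring on one part gives another coloring.

If a sheet at an interior vertex is embedded, then the boundary walk of each of its
regions turns through wedges of constant sign. So the regions are also positive or
negative.

Given a coloring of $L$, a {\em resolution} is a planar unfolding $R$ such that
\begin{enumerate}
\item[(R1)] $R$ has the same strands as $L$ over each double edge not glued in $L$,
\item[(R2)] over each glued edge of $L$, it pairs the two walls of each positive
wedge, and
\item[(R3)] $R\folds L^\circ$.
\end{enumerate}
By (R1) and (R2), the sheets of $R$ which map to an embedded sheet of $L$ at an
interior vertex are exactly the boundary walks of its positive regions.

\begin{lemma}\label{assemble}
Suppose that $L$ is tree-like, that $L\folds K$, and that $R$ is a resolution for
some coloring of $L$. For each sheet of $L$, choose any vertex of $R$ which maps to
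the corresponding vertex of $L^\circ$. Identify two chosen vertices whenever their
sheets are at the same vertex of $L$. The resulting unfolding is admissible, and has
the same crossed edges as $L$.
\end{lemma}

\begin{proof}
By (R3), the components of $R$ correspond to the parts of $L$. Since $L$ is
tree-like, the identifications may be made one at a time, each joining two different
components. So the result is planar. By Lemma \ref{monotone}, it folds onto $L$ and
hence onto $K$. The last assertion follows from (R1) and (R2), because the walls of a
wedge are adjacent in the cyclic order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Lemma \ref{exists}, we may choose an admissible unfolding $L_0$ with the least
possible number $k$ of crossed edges. We first observe that
\begin{itemize}
\item[$(*)$] no admissible unfolding with $k$ crossed edges has a crossed vertex.
\end{itemize}
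Indeed, suppose that the strands of a crossed edge $e$ have a common endpoint in such
an unfolding $L$. By hypothesis $e$ is not pinned, so Lemma \ref{move} gives a planar
unfolding $L'$ in which $e$ is split. Since $L'\folds L'/e=L/e\folds K$, it is
admissible and has $k-1$ crossed edges, which is impossible.

Let $L_0,\ldots,L_r=K$ be any sequence of single folds. We prove by induction on $t$
that
\begin{enumerate}
\item[(a)] $L_t$ is tree-like and has the same crossed edges as $L_0$,
\item[(b)] $L_t$ has a coloring,
\item[(c)] every coloring of $L_t$ has a resolution, and
\item[(d)] $L_t$ has no crossed vertex.
\end{enumerate}
For $t=0$, Lemma \ref{cactus} gives (a). It also shows that the parts are orientable
surfaces, and since $V$ is orientable, (b) follows. The unfolding $L_0^\circ$ is a
resolution for every coloring, and (d) follows from $(*)$.

Now assume (a)--(d) for $L_t$, and let $L_{t+1}=L_t/e$. By (d), the edge $e$ is
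split. In particular it is not pinned, so its ends are interior. Let $x$ and $y$ be
its strands. We may name the ends $v$ and $w$ of $e$ so that one of the following
holds.

\smallskip\noindent
{\em Case 1:} $x$ and $y$ lie on the same sheet over $v$.

\noindent
{\em Case 2:} $x$ and $y$ lie on different sheets at both ends, and have a common
endpoint over $v$.

\smallskip\noindent
In Case 2, $x$ and $y$ lie in different parts, since $L_t$ is tree-like. In either
case, the sheets of $L_{t+1}$ are obtained from those of $L_t$ by contracting the two
gap arcs of $e$.

\medskip\noindent
{\em Proof of (a).} In Case 1, the incidence graph is unchanged if $x$ and $y$ lie on
the same sheet over $w$. Otherwise their two sheets over $w$ are edges of the
incidence graph which leave the same part, and the effect of the fold is to identify
these edges. In Case 2, we first identify the two edges given by the sheets over $v$,
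which leave the same vertex, and thereby merge the two parts. We then identify the
two edges given by the sheets over $w$, which now leave the same part. Identifying
two edges of a tree which leave a common node produces a tree, so $L_{t+1}$ is
tree-like. No crossed edge has been altered.

\medskip\noindent
{\em Proof of (b).} Each of $x$ and $y$ has one wedge which faces the gap between
them. A coloring of $L_t$ is a coloring of $L_{t+1}$ exactly when these two wedges
have the same sign, which we then call the {\em sign of the gap}, and every coloring
of $L_{t+1}$ arises in this way. In Case 1, the common sheet over $v$ is embedded, by
(d), and the gap arc crosses one of its regions. So the two signs always agree. In
Case 2, we make them agree by reversing the coloring, if necessary, on the part
containing $y$.

\medskip\noindent
{\em Proof of (c).} Fix a coloring of $L_{t+1}$, and let $R$ be a resolution for the
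corresponding coloring of $L_t$. By (R1), $x$ and $y$ are also strands of $R$. In
Case 1, let $R_1=R$ and $A=L_t^\circ$. In Case 2, let $R_1$ and $A$ be obtained from
$R$ and $L_t^\circ$ by identifying the endpoints of $x$ and $y$ over $v$, which lie
in different components. In both cases $R_1$ is planar, $R_1\folds A$, and
$A/e=L_{t+1}^\circ$.

If the gap is negative, then the positive wedges of $L_{t+1}$ at $e$ are the one
between the two triangles of $x$ and the one between the two triangles of $y$. So
$R_1$ is already a resolution of $L_{t+1}$.

If the gap is positive, then (R2) calls for the other split pairing over $e$. We
check that Lemma \ref{move} applies to $R_1$ with this pairing. In Case 2, $x$ and
$y$ lie on different sheets at a common vertex, and there is nothing to check. In
Case 1, the gap arc over $v$ crosses a positive region of the common sheet. The
boundary walk of this region is a sheet of $R_1$ which passes through $x$ and $y$.
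The gap arc cuts the region into two disks, and the new pairing replaces this sheet
by their two boundary walks, as required. So Lemma \ref{move} gives a planar
unfolding $R_2$ which satisfies (R1) and (R2) for $L_{t+1}$. By Lemma \ref{monotone},
$$R_2\folds R_2/e=R_1/e\folds A/e=L_{t+1}^\circ,$$
so $R_2$ is a resolution.

\medskip\noindent
{\em Proof of (d).} Suppose that $L_{t+1}$ has a crossed vertex. We will construct an
admissible unfolding with $k$ crossed edges and a crossed vertex, contradicting
$(*)$.

Suppose first that the two strands of a crossed edge lie on different sheets at some
vertex of $L_{t+1}$. Take a resolution for any coloring, and in Lemma \ref{assemble}
choose the endpoints of these strands as the vertices for these two sheets. The
resulting admissible unfolding has a crossed vertex.

Otherwise, both strands of a crossed edge lie on one sheet of $L_{t+1}$. This sheet
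is made up of one or two sheets of $L_t$. Since $L_t$ has no crossed vertex, it must
be made up of two sheets at different vertices of $L_t$. So these are the sheets
$\Lambda$ and $\Lambda'$ over $w$ which contain $x$ and $y$. Each is embedded in
$S_w$, and they meet. Let $U$ and $U'$ be the regions of $\Lambda$ and $\Lambda'$
which contain the interior of the gap arc of $e$. By Lemma \ref{regions}, some
crossed edge $d$ has one strand on $\partial U$ and the other on $\partial U'$.

By (b), and by reversing all the normals if necessary, we may color $L_{t+1}$ so that
the gap is positive. Let $R_1$ and $R_2$ be as in the proof of (c). The regions $U$
and $U'$ are positive, so their boundary walks are the sheets of $R_1$ through $x$
and $y$ over $w$. By Lemma \ref{move}(2), all the corners on these two walks belong
to a single vertex of $R_2$. Both strands of $d$ therefore end at this vertex.
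Applying Lemma \ref{assemble} to $R_2$, we again obtain an admissible unfolding with
$k$ crossed edges and a crossed vertex. This completes the induction.
\end{proof}

\noindent
{\bf Remark:} Planarity is essential in Case 2. For a surface of positive genus the
incidence graph may contain a cycle, so $x$ and $y$ may lie in the same part and face
the gap with opposite signs. Then $L_{t+1}$ has no coloring and the argument stops.
It must stop, in view of the examples in \cite{BZ} and \cite{Li}. Notice also that
reversing one part may change the homotopy class of the surface. We preserve only the
fact that it is planar and folds onto $K$.

\section{Planar Heegaard surfaces}\label{thicken}

In this section we draw two conclusions from Proposition \ref{main}, according to
whether or not $\gamma$ has double points.

Let $L$ be one of the unfoldings $L_t$ in the proposition. Its sheets are embedded,
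so we may build a 3-manifold $N(L)$ as follows. For each sheet over $v$, take a ball
bounded by a copy of $S_v$, with that sheet drawn on it. For each edge of $L$, attach
a 1-handle at the corresponding vertices of two sheets. For each triangle, attach a
thickened triangle along its three sides and three corners. Then $N(L)$ is a
thickening of $L^\circ$, with one component for each part, and the edges in $\gamma$
determine a copy of $\gamma$ in $\partial N(L)$.

\begin{lemma}\label{onefold}
The manifold $N(L_{t+1})$ is obtained from $N(L_t)$ by attaching a ball, away from
$\gamma$, along an annulus, along a disk, or along two disks in different components.
\end{lemma}

\begin{proof}
Let $L_{t+1}=L_t/e$, and let $x$ and $y$ be the strands of $e$ in $L_t$. Since $e$ is
split, the 1-handle $e\times D^2$ of $N(L_{t+1})$ contains a rectangle, the product
of $e$ with a diameter, which separates the two triangles of $x$ from the two
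triangles of $y$. At an end of $e$ where $x$ and $y$ lie on different sheets of
$L_t$, these sheets are disjoint, since $L_{t+1}$ has no crossed vertex. So they are
separated by a circle which crosses the gap arc once. We extend the rectangle across
the ball at that end by a disk bounded by this circle.

Call the extended rectangle $\Delta$. Removing a product neighborhood
$\Delta\times I$ divides the 1-handle in two, and divides the ball at an end of $e$
in two exactly when $L_t$ has two sheets there. What remains is $N(L_t)$. The ball
$\Delta\times I$ meets it in the two disks $\Delta\times\partial I$, together with
one band joining these disks for each end of $e$ at which $x$ and $y$ lie on the same
sheet. With two bands we get an annulus, and with one we get a disk. If there is no
band, then $x$ and $y$ lie in different parts, since $L_t$ is tree-like. Finally,
$\Delta$ misses $\gamma$, because the ends of $e$ are interior.
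\end{proof}

\medskip\noindent
{\bf Theorem \ref{planar}.} {\em
Let $\gamma$ be a non-empty spanning system of disjoint simple closed curves in the
boundary of an orientable handlebody $V$. Then $\gamma$ bounds a planar Heegaard
surface in $V$.}

\begin{proof}
There are no pinned edges, so Proposition \ref{main} applies. By Lemma \ref{cactus},
each component of $N(L_0)$ is the product of a planar surface with an interval. By
Lemmas \ref{onefold} and \ref{operations}, each component of each $N(L_t)$ has a
planar Heegaard surface, relative to the curves of $\gamma$ which it contains.

Each component of $\Lambda_i$ contains an edge in $D$, because each curve of $\gamma$
meets $\partial D$. So every part of $K$ has a sheet at $v_1$ and a sheet at $v_2$.
Since $K=L_r$ is tree-like, it has only one part and only one sheet at each vertex.
Hence $N(K)$ is a regular neighborhood of $K$ in $V$, and $(N(K),\gamma)$ has a
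planar Heegaard surface.

It remains to compare $N(K)$ with $V$. Thicken the disks, so that
$V=B_1\cup(D\times I)\cup B_2$, and let $C$ be a regular neighborhood of $K\cap D$ in
$D$. A regular neighborhood in $B_i$ of the cone on $\Lambda_i$ is carried onto $B_i$
by a homeomorphism which is the identity near $\Lambda_i$ in $\partial B_i$. So we
may identify $N(K)$ with $B_1\cup(C\times I)\cup B_2$, preserving $\gamma$. Since $C$
meets every disk, $D$ is obtained from $C$ by attaching 2-dimensional 1-handles and
2-handles away from $\gamma$. Their products with $I$ are 2-handles and 3-handles
attached to $N(K)$, and Lemma \ref{operations} completes the proof.
\end{proof}

If $\gamma$ is not embedded, we obtain a simple arc instead.

\begin{prop}\label{arc}
Suppose that the spanning system $\gamma$ has a double point. Then there exist a
connected planar surface $P'$, a $\pi_1$-surjective map $f':P'\to V$ whose
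restriction to $\partial P'$ parametrizes the curves $\gamma_i$ up to orientation,
and a properly embedded arc $\delta\subset P'$, such that $\delta$ joins the two
preimages in $\partial P'$ of a double point of $\gamma$ and $f'(\delta)$ is a
null-homotopic loop.
\end{prop}

\begin{proof}
There is a pinned edge. It is crossed in every admissible unfolding and glued in $K$,
so the conclusion of Proposition \ref{main} fails. Therefore there is an admissible
unfolding $L$ in which the strands of some pinned edge have a common endpoint $p$,
which must be interior. Let $P'=S(L)$ and let $f'$ be the composition
$$S(L)\to L\to K\to V,$$
where the first map collapses each inserted planar surface to a point. The first map
is $\pi_1$-surjective because these surfaces are connected, and the second because
$L\folds K$. The third is $\pi_1$-surjective because $K$ contains an arc from $v_1$
to $v_2$ through each disk. We obtain $\delta$ by joining the two strands by an
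embedded arc in the surface inserted at $p$. Its image runs along the pinned edge and
back.
\end{proof}

\section{Groups generated by half-turns}\label{orbifolds}

In this section we prove Theorems \ref{halfturns} and \ref{bridge}. Let $Z$ be a
compact connected 3-manifold, let $T$ be a non-empty properly embedded 1-manifold in
$Z$, and let $E$ be the closure of the complement of a regular neighborhood of $T$.
Let $G$ be the quotient of $\pi_1(E)$ by the normal closure of the squares of the
meridians of $T$.

\begin{prop}\label{squares}
If $G$ is generated by the images of $n\ge1$ meridians, then $E$ has a planar
Heegaard surface whose boundary consists of $2n$ meridians of $T$.
\end{prop}

\begin{proof}
Remove neighborhoods of finitely many properly embedded arcs, or tunnels, from $E$ to
obtain a handlebody $V$. Then $E$ is recovered from $V$ by attaching one 2-handle for
each tunnel. In $\partial V$ consider the attaching annuli of these handles, together
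with one meridional annulus for each component of $T$, chosen so that all the annuli
are disjoint. We call an element of $\pi_1(V)$ a {\em tunnel element} or a
{\em meridian} if it is conjugate to the core, with either orientation, of an annulus
of the first or the second kind. A {\em square} is the square of a meridian. The
kernel of $\pi_1(V)\to G$ is generated by the tunnel elements and the squares.

Consider finite sequences which generate $\pi_1(V)$, have product $1$, and consist of
$2n$ meridians together with some squares and tunnel elements. Such a sequence
exists. Indeed, since $\pi_1(V)$ is finitely generated, it is generated by $n$
meridians and finitely many squares and tunnel elements, and we may follow each
generator by its inverse. Choose a sequence with as few squares as possible.
Represent its entries by curves in disjoint sub-annuli of our annuli, using a simple
curve for each meridian or tunnel element and a curve with exactly one double point
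for each square. These curves form a spanning system $\gamma$.

We claim that there are no squares. Otherwise, let $P'$, $f'$ and $\delta$ be given by
Proposition \ref{arc}. Both ends of $\delta$ map to the double point $z$ of a curve
representing a square. After a homotopy relative to $\partial P'$, we may assume that
$f'(\delta)=z$. The double point divides the curve into two loops, which both
represent one element $u\in\pi_1(V,z)$. Since $P'$ is planar and the ends of $\delta$
lie on the same boundary circle, $\delta$ cuts $P'$ into planar surfaces $P_1$ and
$P_2$. The boundary circle of $P_i$ which contains $\delta$ represents $u^{\pm1}$.
Standard generators of $\pi_1(P_1)$ and $\pi_1(P_2)$, going around the other boundary
circles, therefore give elements of $\pi_1(V,z)$ with
$$y_1\cdots y_k=u^{\pm1}\qquad\text{and}\qquad y'_1\cdots y'_l=u^{\pm1}.$$
Together they generate $f'_*(\pi_1(P'))=\pi_1(V)$. If necessary, replace the second
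list by the list of its inverses in reverse order. The concatenation of the two lists
then has product $1$. Its entries correspond, up to conjugacy and inversion, to the
curves of $\gamma$ other than the one through $z$. So we have found a sequence with
$2n$ meridians and one square fewer, which is a contradiction.

Thus $\gamma$ is embedded, and by Theorem \ref{planar} it bounds a planar Heegaard
surface in $V$. Slice each 2-handle of $E$ into parallel 2-handles, each of which is
attached either along a component of $\gamma$ or along an annulus missing $\gamma$.
Lemma \ref{operations} now gives a planar Heegaard surface for $E$ bounded by the
$2n$ meridians.
\end{proof}

Let $F$ be the surface given by Proposition \ref{squares}. The components of
$\partial E-\partial F$ are planar, so $\partial F$ includes a meridian of each
closed component of $T$. Cap off $F$ with meridian disks to obtain a sphere
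$\Sigma\subset Z$ which meets $T$ in $2n$ points. The rest of the regular
neighborhood of $T$, outside $\Sigma\times I$, consists of balls $D^2\times J$, where
$J$ is an arc of $T$. So $Z$ is obtained from $\Sigma\times I$ by attaching
\begin{enumerate}
\item[(i)] 2-handles and 3-handles which are disjoint from $T$, and then
\item[(ii)] the balls $D^2\times J$, each along an annulus, a disk or a sphere,
according as $J$ has zero, one or two endpoints in $\Sigma\times\partial I$.
\end{enumerate}
Both theorems follow quickly from this description.

\medskip\noindent
{\bf Theorem \ref{halfturns}.} {\em
Let $\tau$ be a smooth orientation-preserving involution of a compact, connected,
orientable $3$-manifold $M$. If $\pi_1(M/\tau)$ is generated by $n$ half-turns, then
$M$ has a $\tau$-invariant Heegaard surface of genus $n-1$ on which $\tau$ acts as a
hyperelliptic involution.}

\begin{proof}
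The underlying space $Z$ of $M/\tau$ is an orientable 3-manifold, and $M\to Z$ is a
double cover branched over a properly embedded 1-manifold $T$. We have
$\pi_1(M/\tau)=G$, and the half-turns are the images of the meridians. Let $\Sigma$ be
as above. Its preimage $\tilde\Sigma$ is a double cover of the sphere branched over
$2n$ points, so it has genus $n-1$ and $\tau$ is hyperelliptic on it. Each handle in
(i) lifts to two handles. Each ball in (ii) lifts to a ball, again attached along an
annulus, a disk or a sphere. So $M$ is obtained from $\tilde\Sigma\times I$ by
attaching 2-handles and 3-handles.
\end{proof}

\medskip\noindent
{\bf Theorem \ref{bridge}.} {\em
The bridge number of a link in $S^3$ is the least number of meridians whose images
generate its $\pi$-orbifold group.}

\begin{proof}
The group of an $n$-bridge link is generated by $n$ meridians. Conversely, suppose
that $n$ meridians generate the $\pi$-orbifold group of a link $T$, and let $\Sigma$
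be as above. Since $T$ is closed, every ball in (ii) is attached along a sphere. Turn
the handle decomposition upside down. Each side of $\Sigma$ is then obtained from a
collection of balls, each of which misses $T$ or meets it in one unknotted arc, by
attaching 1-handles disjoint from $T$. These handles are arranged in a tree, because
$\Sigma$ is a sphere. So each side is a trivial $n$-string tangle.
\end{proof}

\section{Manifolds of rank two}\label{applications}

It remains to find involutions whose orbifold groups are generated by three
half-turns.

Let $H$ be a compact 3-manifold whose interior is a finite volume hyperbolic manifold
${\bf H}^3/\Gamma$, and suppose that $\Gamma=\langle a,b\rangle$. Since $\Gamma$ is
non-elementary, $a$ and $b$ have no common fixed point at infinity. So there is a
rotation $\iota$ of order two with
$$\iota a\iota=a^{-1}\qquad\text{and}\qquad\iota b\iota=b^{-1},$$
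namely the M\"obius transformation with matrix $ab-ba$ (see J\o rgensen \cite{J}). It
normalizes $\Gamma$, and does not lie in $\Gamma$, which is torsion-free. After
removing invariant cusp neighborhoods, we obtain an orientation-preserving involution
$\tau_H$ of $H$. The group $\pi_1(H/\tau_H)=\langle\Gamma,\iota\rangle$ is generated
by the half-turns $\iota$, $\iota a$ and $\iota b$. So, by Theorem \ref{halfturns},
$H$ has a Heegaard surface of genus two.

Knowing the genus of $H$ is not enough for the manifolds in case (2) of Theorem
\ref{BWthm}, since the fiber of $S$ need not be well placed with respect to a given
splitting of $H$. We extend the involution instead.

\begin{lemma}\label{mixed}
If $M=S\cup H$ is as in case (2) of Theorem \ref{BWthm}, then $M$ has an
orientation-preserving involution $\tau$ such that $\pi_1(M/\tau)$ is generated by
three half-turns.
\end{lemma}

\begin{proof}
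Let $T_0=S\cap H$ and write $\pi_1(H)=\langle a,b\rangle$, where $a\in\pi_1(T_0)$ is
the fiber of $S$. Let $\iota$ and $\tau_H$ be as above, and normalize so that $a$
fixes $\infty$. Since $\iota$ inverts $a$, it has the form $z\mapsto c-z$. So $\tau_H$
preserves $T_0$, and acts on it as $-1$ in linear coordinates whose origin $o$ is the
image of the point where the axis of $\iota$ meets the horosphere over $T_0$.

Let $Y$ be a pair of pants with boundary circles $c_0$, $c_1$ and $c_2$. The manifold
$S$ is obtained from $Y\times S^1$ by attaching a solid torus $U_1$ to
$c_1\times S^1$ and, if its base is a disk, another solid torus to $c_2\times S^1$.
Here $T_0=c_0\times S^1$. Let $r$ be the reflection of $Y$ in its three seams. The
involution $(y,\zeta)\mapsto(r(y),\bar\zeta)$ of $Y\times S^1$ preserves orientation
and acts as $-1$ on each boundary torus. Every gluing map of tori is isotopic to a
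linear map, which commutes with $-1$. So this involution extends over the solid tori,
reversing their cores, and we may match it with $\tau_H$ to obtain an involution
$\tau$ of $M$. Let $s$ be the seam from $c_0$ to $c_1$. We choose the origin of
$c_0\times S^1$ so that $o$ is the initial point of the arc $s\times\{1\}$, which is
fixed pointwise by $\tau$.

Take $o$ as base point, so that $\iota$ is the lift of $\tau$ which fixes the base
point of the universal cover. Let $x$ generate $\pi_1(U_1)$, based at $o$ by means of
$s\times\{1\}$. Then $\iota$ preserves the corresponding lift $D^2\times{\bf R}$ of
$U_1$, and $\iota$ and $\iota x$ both act on it as rotations of order two which
exchange its ends. So $\iota$, $\iota x$ and $\iota b$ are half-turns. The group
which they generate contains $x$ and $b$. It contains the fiber $a$, which is a power
of $x$, so it contains $\pi_1(H)$ and in particular $\pi_1(T_0)$. The groups
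$\pi_1(T_0)$ and $\pi_1(c_1\times S^1)$ generate $\pi_1(Y\times S^1)$, which surjects
onto $\pi_1(S)$, and the second of them maps into $\langle x\rangle$. Hence our group
contains $\pi_1(S)$ as well, and so it is all of $\pi_1(M/\tau)$.
\end{proof}

\medskip\noindent
{\bf Theorem \ref{ranktwo}.} {\em
Let $M$ be a compact, orientable, irreducible $3$-manifold with empty or toroidal
boundary, which is neither Seifert fibered nor a Sol manifold. If $\pi_1(M)$ is
generated by two elements, then either $M$ has Heegaard genus two or $M$ is a
Weidmann manifold.}

\begin{proof}
A manifold with empty or toroidal boundary and Heegaard genus at most one is Seifert
fibered, so it is enough to find a splitting of genus two. By the Geometrization
Theorem \cite{Per}, either $M$ is hyperbolic or its JSJ decomposition is non-trivial.
We dealt with the first possibility above. In the second, we apply Theorem
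\ref{BWthm}. Cases (1) and (3) give the desired conclusion, and case (4) does not
occur, by \cite{MW}. In case (2), Lemma \ref{mixed} and Theorem \ref{halfturns}
provide a Heegaard surface of genus two.
\end{proof}

\medskip\noindent
{\bf Theorem \ref{knots}.} {\em
If the group of a non-trivial knot in $S^3$ is generated by two elements, then the
knot has tunnel number one. In particular, its group is a one-relator group.}

\begin{proof}
Let $M$ be the exterior of the knot. If $M$ is Seifert fibered, then the knot is a
torus knot, and so has tunnel number one. Otherwise, since $M$ is not closed, Theorem
\ref{ranktwo} shows that it has a Heegaard splitting of genus two. One side is a
handlebody, and the other is a collar of $\partial M$ together with a single
1-handle, whose core is an unknotting tunnel. Dually, $M$ is obtained from a
handlebody of genus two by attaching one 2-handle.
\end{proof}

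\end{document}
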